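\documentclass[aps,onecolumn,notitlepage]{revtex4-1}
\usepackage{amsmath,amssymb,bm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\begin{document}

\title{Proof of self-evaporation in a three-dimensional quantum droplet}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the self-evaporation regime of quantum droplets exists, and we
derive its relaxation law. For an open interval of chemical potentials around
$\mu=-0.18$, a droplet of the three-dimensional extended Gross-Pitaevskii
equation has no bound collective mode of any angular momentum, whether below
the particle emission threshold, at the threshold, or inside the continuum. We
then consider the full non-linear evolution and show that every sufficiently
small excitation, spherical or not, is expelled. The density approaches that of
a stationary droplet as $t^{-3/2}\cos(|\mu|t-\varphi)$, with a profile fixed by
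the threshold scattering solution. No spectral property is assumed and no
numerical solution is used.
\end{abstract}

\maketitle

\section{Introduction}

An attractive Bose mixture can be stabilized by quantum fluctuations and form a
self-bound droplet \cite{petrov}, as observed with $^{39}$K atoms
\cite{cabrera,semeghini}. By diagonalizing the Bogoliubov equations
numerically, Petrov found that for rescaled atom numbers $20.1<N<94.2$ all
collective excitations lie above the emission threshold $-\mu$ \cite{petrov}.
Such a droplet should lose its excitation energy by emitting atoms, a process
called \textit{self-evaporation}.

Ferioli \textit{et al.} simulated this process in spherical symmetry
\cite{ferioli}. They fitted the droplet size with damped cosines on successive
time intervals, and found that the frequency drifts down to $-\mu$ while the
damping becomes very slow. Later work computed the spectrum in more detail
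\cite{hu} and extended the simulations to heteronuclear \cite{fort} and
imbalanced \cite{flynn} mixtures. These results are numerical. To our
knowledge, the existence of the regime has not been proved, and its late-time
law has not been derived.

General theorems on the asymptotic stability of three-dimensional solitons
\cite{cuccagna,rss1} do not settle the question, because they \textit{assume}
the absence of bound modes, threshold resonances and embedded eigenvalues. The
absence of bound modes has been proved for the three-dimensional cubic
equation, whose soliton is unstable \cite{costin}. Unconditional asymptotic
stability is known for a one-dimensional cubic-quintic equation \cite{martel}.
For the droplet, the profile has no closed form, and bound modes do occur on
both sides of Petrov's window. A proof must therefore be quantitative.

In this paper we give such a proof. In Sec.~\ref{sec:droplets} we recall the
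stationary droplets. In Sec.~\ref{sec:linear} we exclude all bound excitations
for an interval of chemical potentials. In Sec.~\ref{sec:nonlinear} we prove
that the non-linear evolution relaxes, and we obtain its leading term.
Section~\ref{sec:conclusions} compares the results with the simulations and
states their limits. The explicit estimates are in the two appendices.

\section{Self-bound droplets}
\label{sec:droplets}

In the units of Refs.~\cite{petrov,ferioli}, the droplet wave function obeys
\begin{equation}
i\partial_t\phi=\Big[-\tfrac12\Delta-3|\phi|^2+\tfrac52|\phi|^3\Big]\phi ,
\qquad N=\int|\phi|^2d^3r .
\label{gp}
\end{equation}
We write $\omega=-\mu=\kappa^2/2$. For $0<\omega<1/2$ there is a solution
$e^{i\omega t}Q_\omega(r)$ with $Q_\omega>0$, unique up to translations. It is
radial and decreasing, depends smoothly on $\omega$, and decays as
$e^{-\kappa r}/r$ \cite{lewin}. Small oscillations of frequency $\Lambda/2$
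solve
\begin{equation}
L_+f=\Lambda p,\qquad L_-p=\Lambda f,\qquad L_\pm=-\Delta+\kappa^2+U_\pm ,
\label{bdg}
\end{equation}
where
\begin{equation}
U_+=-18Q^2+20Q^3,\qquad U_-=-6Q^2+5Q^3,\qquad b\equiv U_--U_+=12Q^2-15Q^3 .
\end{equation}
The emission threshold is $\Lambda=\kappa^2$. The kernels of $L_-$ and $L_+$
are spanned by $Q$ and by the components of $\nabla Q$, respectively
\cite{lewin}.

In the sector of angular momentum $\ell$ we multiply the radial functions by
$r$, so that $-\Delta$ becomes $-\partial_r^2+\ell(\ell+1)/r^2$ on
$(0,\infty)$. We denote by $L[f]$ the quadratic form of an operator $L$, and we
set
\begin{equation}
u=rQ,\qquad y=-Q'/Q,\qquad \psi=-rQ'=yu .
\end{equation}
The positive zero modes $u$ and $\psi$ show that $L_-\ge0$ for all $\ell$, and
that $L_+\ge0$ for $\ell\ge1$. For $\ell=0$ one has $L_+\psi=-2\psi/r^2$.

\section{Self-evaporation}

\subsection{Linear regime}
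\label{sec:linear}

\begin{theorem}
\label{th1}
There is an open interval $\mathcal I\ni0.18$ such that, for all
$\omega\in\mathcal I$, $dN/d\omega>0$ and Eq.~(\ref{bdg}) has no nontrivial
square-integrable solution for any complex $\Lambda\ne0$. It also has no
threshold resonance, that is, no nontrivial $O(1/r)$ solution in
$\mathbb R^3$ at $\Lambda=\pm\kappa^2$.
\end{theorem}

The proof is based on the Bogoliubov form at threshold. With
$T_\pm=L_\pm-\kappa^2$, we define in each sector
\begin{equation}
\mathcal E_\ell[f,p]=T_+[f]+T_-[p]+\kappa^2\|f-p\|^2 .
\end{equation}
Its domain $\mathcal D$ consists of the pairs that vanish at the origin and have
$f',p',f-p\in L^2$. It contains the threshold resonances. The following lemmas
are proved in Appendices~\ref{appA} and \ref{appB}.

\begin{lemma}
\label{lem1}
For $\omega=0.18$, $r^2Q\le2.56$ and $y/r^2$ is strictly decreasing.
\end{lemma}

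\begin{lemma}
\label{lem2}
For $\omega=0.18$, $\mathcal E_0[f,p]>0$ whenever $f\neq0$ and
$\langle f,u\rangle=0$.
\end{lemma}

\noindent\textit{Proof of Theorem~\ref{th1}.} We first take $\omega=0.18$, so
that $\kappa^2=0.36$.

\textit{Stability.} Since $L_+[f]=\mathcal E_0[f,0]$, Lemma~\ref{lem2} gives
\begin{equation}
L_+[f]>0\qquad\text{for }\ell=0,\quad 0\neq f\perp u .
\label{vk}
\end{equation}
We have $L_+\partial_\omega u=-2u$ and $L_+[\psi]<0$. If
$\langle u,\partial_\omega u\rangle=0$, then $\partial_\omega u$ violates
(\ref{vk}). If this product is negative, then (\ref{vk}) makes $L_+$ positive
on the whole sector, which is false. Hence $dN/d\omega>0$.

A solution of (\ref{bdg}) with $\Lambda\ne0$ has $f\perp Q$, and
$L_+[f]L_-[p]=\Lambda^2|\langle f,p\rangle|^2$ with $L_-[p]>0$. Thus $\Lambda$
is real, and by changing the sign of $p$ we may take $\Lambda>0$. A mode with
$\Lambda\le\kappa^2$, or a resonance, would satisfy
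\begin{equation}
\mathcal E_\ell[f,p]=2(\Lambda-\kappa^2)\langle f,p\rangle\le0 ,
\label{neg}
\end{equation}
where the middle expression is read as zero for a resonance.

\textit{Monopole and dipole modes.} For $\ell=0$, Eq.~(\ref{neg}) contradicts
Lemma~\ref{lem2}. For $\ell=1$, the lemma shows that $\mathcal E_1$ is positive
definite on the hyperplane $f\perp u$. In this sector $L_+\psi=0$ and
$L_-(ru)=2\psi$, so any mode satisfies
$\langle p,\psi\rangle=\langle f,ru\rangle=0$. It is therefore
$\mathcal E_1$-orthogonal to the pair $(\psi,\kappa^2ru/2)$, on which
$\mathcal E_1=-\kappa^4\langle\psi,ru\rangle/2<0$. The two pairs would span a
plane on which $\mathcal E_1\le0$, and this plane would meet the hyperplane in
a nonzero vector. This is impossible.

\textit{Modes with $\ell\ge2$.} Define the nondecreasing function
$\widetilde U(Q)=15Q^2-16Q^3$ for $Q\le5/8$, continued by the constant $125/64$
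for $Q\geq 5/8$. Pointwise,
\begin{equation}
U_+f^2+U_-p^2+0.36(f-p)^2\ge-\widetilde U\,(f^2+p^2).
\end{equation}
For $Q\le5/8$ the determinant condition reads
$Q^2(3-4Q)(9-11Q)\le0.36(6-7Q)$. It follows from $Q^2(3-4Q)\le1/4$ for
$Q\ge0.4$, and from $Q^2(3-4Q)\le0.224$ for $Q\le 0.4$. For $Q\ge5/8$ the
inequality follows from $U_+\ge-2.16$ and $U_-\ge-1.28$.

As in Ref.~\cite{ggmt}, we put $r=e^s$ and $f=\sqrt r\,w$. The form
$\int[f'^2+(6/r^2-\widetilde U)f^2]dr$ becomes
$\int[w_s^2+(25/4-r^2\widetilde U)w^2]ds$. We then use the bound
$-\partial_s^2-V\ge-(\frac3{16}\int V^2)^{2/3}$ on the line \cite{keller}. By
Lemma~\ref{lem1},
\begin{equation}
\int(r^2\widetilde U)^2ds\le\frac{2.56^2}{2}\int_0^\infty
\frac{\widetilde U(Q)^2}{Q^3}\,dQ=64 .
\end{equation}
Since $12^{2/3}<25/4$, $\mathcal E_\ell$ is positive definite for $\ell\ge2$,
which excludes (\ref{neg}).

\textit{Embedded modes.} Let $\Lambda>\kappa^2$. By the asymptotic theory of
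linear differential equations, a square-integrable solution can be normalized
so that $f\sim-p\sim e^{-\sqrt{\kappa^2+\Lambda}\,r}$. We follow its signs
inward. Sign arguments have been used for other ground states, and there is
recent progress on this question \cite{collot,li,kim}; we claim no priority for
this step.

For $\ell\ge1$, let $(r_1,\infty)$ be the largest interval on which $f>0>p$.
One of the two functions vanishes at $r_1$. Cutting it off there gives $L_+$ or
$L_-$ the negative value $\Lambda\int_{r_1}^\infty fp$, which is impossible.

For $\ell=0$, let $j$ be the solution of $L_+j=0$ that behaves as
$e^{-\kappa r}$ at infinity. It has at most one positive zero. Indeed, two
nodal intervals would give a function $f\perp u$ with $L_+[f]=0$, against
(\ref{vk}). Pairing with $\psi=O(r^2)$ gives $\int uj\,y/r^2=0$. Thus $j$
changes sign once, from negative to positive. Since $y/r^2$ decreases,
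\begin{equation}
\int_0^\infty uj\,dr>0 ,
\label{uj}
\end{equation}
and consequently $\int_r^\infty uj>0$ for every $r$.

Now put $\zeta(r)=\int_r^\infty uf$ and $w=-p/u$, so that
$u^2w'=-\Lambda\zeta$. Since $\zeta(0)=0$, $\zeta$ has a last zero $r_1\ge0$.
Beyond it $w$ decreases strictly to zero. Let $h$ solve $L_+h=-u$ with
$h(r_1)=h'(r_1)=0$, and put $I(r)=\int_{r_1}^ruh$. Two integrations by parts
give $\int_{r_1}^\infty hL_+f=-\zeta(r_1)=0$. Since $L_+f=-\Lambda uw$, this
means
\begin{equation}
\int_{r_1}^\infty I\,w'\,dr=0 .
\label{contra}
\end{equation}
We show that $I>0$, which contradicts (\ref{contra}).

The function $h$ is positive just beyond $r_1$. It is also positive at large
$r$, because $j^2(h/j)'=\int_{r_1}^ruj$ has a positive limit. It therefore
suffices to check $I(r_2)>0$ at each zero $r_2>r_1$ of $h$. Let $h_\pm\ge0$ be
the positive and negative parts of $h$ on $(r_1,r_2)$, and let
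$X_\pm=\int uh_\pm$. Then $L_+[h_\pm]=\mp X_\pm$. If $X_->0$, we apply
(\ref{vk}) to $X_-h_+-X_+h_-$ and obtain $X_+X_-(X_+-X_-)>0$. In either case
$I(r_2)=X_+-X_->0$.

\textit{Nearby values of $\omega$.} The argument needs only three properties:
the conclusion of Lemma~\ref{lem2}, the positivity of $\mathcal E_2$, and
(\ref{uj}). The last is open in $\omega$ by continuity of $j$. Each form is a
squared Hilbert norm plus a compact form that is continuous in $\omega$, so
positive definiteness implies coercivity and is also open. For $\mathcal E_0$
we apply this on $\{f,p\perp u\}$. This suffices because, when $f\perp u$,
adding a multiple of $u$ to $p$ leaves $\mathcal E_0$ unchanged.
\hfill$\square$

\subsection{Non-linear regime}
\label{sec:nonlinear}

For $\omega\in\mathcal I$, let $(f_*,p_*)$ be the radial solution of
(\ref{bdg}) in $\mathbb R^3$ at $\Lambda=\kappa^2$ with $f_*,p_*\to1$ at
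infinity. It describes an atom scattering off the droplet at zero energy. It is
constructed below, and it is unique by Theorem~\ref{th1}.

\begin{theorem}
\label{th2}
Let $\omega_0\in\mathcal I$ and $\phi(0)=Q_{\omega_0}+\epsilon\chi$, with
$\|\chi\|_{H^2}+\|\chi\|_{L^1}\le1$ and $0<\epsilon<\epsilon_0(\omega_0)$. Then
there are a uniformly moving droplet solution $S_\infty$, with
$\omega_\infty=\omega_0+O(\epsilon)$, and a function $\eta_+\in L^2$ such that
\begin{equation}
\|\phi(t)-S_\infty(t)-e^{it\Delta/2}\eta_+\|_{L^2}\to0\qquad(t\to\infty).
\label{scat}
\end{equation}
There are also a constant $A$ and a center $\bm R(t)$, within $O(1/t)$ of that
of $S_\infty$, such that
\begin{equation}
|\phi(\bm R(t)+\bm r,t)|^2=Q^2+\frac{2|A|}{t^{3/2}}\,Q f_*
\cos(\omega_\infty t-\arg A)+o(t^{-3/2})
\label{law}
\end{equation}
in $L^2$ of every ball, with $Q$ and $f_*$ taken at $\omega_\infty$. For fixed
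$\chi$ and $\epsilon\to0$,
\begin{equation}
A=\frac{\epsilon}{(2\pi i)^{3/2}}\int
\big(p_*\,\mathrm{Re}\chi+if_*\,\mathrm{Im}\chi\big)\,d^3r+o(\epsilon).
\label{ampl}
\end{equation}
\end{theorem}

The exponent $3/2$ is thus attained, for small $\epsilon$, whenever the
integral in (\ref{ampl}) is nonzero. The modulation scheme in the proof follows
Refs.~\cite{cuccagna,rss1}. The threshold expansion is the analogue of that of
Jensen and Kato for scalar operators \cite{jensen}.

\medskip
\noindent\textit{Proof. Linear decay.} For $\vec\eta=(\eta,\bar\eta)$ the
linearized equation is $i\partial_t\vec\eta=\mathcal H\vec\eta$, where
$\mathcal H=\mathcal H_0+V$ and $\mathcal H_0=\sigma_3(\omega-\Delta/2)$. The
matrix $V$ is real, smooth and exponentially decaying, and
$\mathcal H^T=\sigma_3\mathcal H\sigma_3$.

Since $dN/d\omega>0$, the generalized kernel consists of the eight modes that
change the phase, frequency, position and velocity of the droplet. Let $\Pi$ be
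the complementary spectral projection and $\mathcal U(t)=e^{-it\mathcal H}\Pi$.
This evolution is uniformly bounded on $H^1$ \cite{weinstein}, and hence on
$L^2$ by duality and interpolation.

We use the following result of Rodnianski, Schlag and Soffer (Secs.~7 and 8 of
Ref.~\cite{rss2}). Suppose that $V$ and the generalized kernel are as above,
that the spectrum is real, with no other eigenvalues and no threshold
resonances, and that $\mathcal U$ is uniformly bounded on $L^2$. Then
$\|\mathcal U(t)\Phi\|_\infty\le Ct^{-3/2}\|\Phi\|_{L^1\cap L^2}$.
Theorem~\ref{th1} supplies the spectral hypotheses.

For $t\le1$, the free evolution maps the Bessel potential space $H^{2/3,5/4}$
into $H^{2/3,5}\subset L^\infty$ with norm $Ct^{-9/10}$. Iterating Duhamel's
formula gives the same bound for $\mathcal U$. With
$Z=L^1\cap L^2\cap H^{2/3,5/4}$ and $\langle t\rangle=1+t$, we thus have
\begin{equation}
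\|\mathcal U(t)\|_{Z\to L^\infty}\le C\min(t^{-9/10},t^{-3/2}),\qquad
\|\mathcal U(t)\|_{H^2\cap L^1\to L^\infty}\le C\langle t\rangle^{-3/2}.
\label{disp}
\end{equation}
The constants are locally uniform in $\omega$. After rescaling, a small change
of $\omega$ changes $V$ and $\Pi$ by small localized terms, which Duhamel's
formula absorbs.

\textit{Non-linear decay.} The solution is global and continuous in $H^2$. By
orbital stability \cite{weinstein} we can write $\phi=S+\eta$, where
$S=e^{i\vartheta+i\bm v\cdot(\bm r-\bm R)}Q_\omega(\bm r-\bm R)$ has
time-dependent parameters and $\eta$ is symplectically orthogonal to the eight
modes of $S$. For all times,
$\|\eta\|_{H^1}+|\omega-\omega_0|+|\bm v|\le C\epsilon$.

Put $m(t)=\|\eta(t)\|_\infty$, and suppose that
$m\le K\epsilon\langle t\rangle^{-3/2}$ on $[0,t_1]$. The part $\mathcal N$ of
the equation that is non-linear in $\eta$ obeys
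\[
|\mathcal N|\le C(|S|+|\eta|)|\eta|^2,\qquad
|\nabla\mathcal N|\le C(|S|+|\eta|)|\eta||\nabla\eta|+C|\nabla S||\eta|^2 .
\]
Hence $\|\mathcal N\|_Z\le C(m^2+\epsilon m)$ and $\|\mathcal N\|_2\le Cm^2$.
Differentiating the orthogonality conditions gives
\begin{equation}
|\dot\omega|+|\dot{\bm v}|+|\dot{\bm R}-\bm v|
+|\dot\vartheta-\omega-v^2/2|\le Cm^2 .
\label{mod}
\end{equation}

Let $S_1$ be the exact droplet solution that equals $S$ at time $t_1$. We work
in its rest frame and remove its phase. By (\ref{mod}), the parameters of $S$
and $S_1$ differ by at most
$C\int_t^{t_1}(1+s-t)m(s)^2ds\le C_K\epsilon^2\langle t\rangle^{-1}$. Then
$i\partial_t\vec\eta=\mathcal H\vec\eta+\mathcal F$, with $\mathcal H$ the
time-independent operator of $S_1$.

The source $\mathcal F$ contains $\mathcal N$, smooth localized terms of size
(\ref{mod}), and the difference of the potentials of $S$ and $S_1$ acting on
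$\eta$. By interpolation between $L^{5/4}$ and $W^{1,5/4}$, the $Z$ norm of the
last term is at most
$C_K\epsilon^2\langle t\rangle^{-1}m^{1/3}\epsilon^{2/3}$. Therefore
\begin{equation}
\|\mathcal F\|_Z\le C_K\epsilon^2\langle t\rangle^{-3/2},\qquad
\|\mathcal F\|_2+\|(1-\Pi)\vec\eta\|_{L^2\cap L^\infty}
\le C_K\epsilon^2\langle t\rangle^{-5/2},
\label{source}
\end{equation}
where the bound on $(1-\Pi)\vec\eta$ follows from the orthogonality to the
modes of $S$. We insert (\ref{disp}) and (\ref{source}) into
\begin{equation}
\Pi\vec\eta(t)=\mathcal U(t)\vec\eta(0)
-i\int_0^t\mathcal U(t-s)\mathcal F(s)\,ds
\label{duh}
\end{equation}
and obtain $m\le(C\epsilon+C_K\epsilon^2)\langle t\rangle^{-3/2}$.

Choosing $K=2C$ and then $\epsilon$ small, a continuity argument gives the
bound on $m$ for all times. Letting $t_1\to\infty$ defines $S_\infty$, with
$\omega(t)-\omega_\infty=O(t^{-2})$, and (\ref{source}) holds in its frame.
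Since $\|V\vec\eta+\mathcal F\|_2$ is integrable in time, (\ref{scat}) follows.

\textit{Leading term.} From now on $\omega=\omega_\infty$. Put
$\mathcal U_0(t)=e^{-it\mathcal H_0}$, and define the operator-valued measures
\[
\mathsf A(ds)=\Pi\,\delta_0-i\,\mathcal U(s)V\,ds,\qquad
\mathsf B(ds)=\Pi\,\delta_0-iV\mathcal U(s)\,ds .
\]
Taking Laplace transforms and using the resolvent identity on each side, one
finds the exact formula
\begin{equation}
t\,\mathcal U(t)=\iint_{\tau=t-s_1-s_2\ge0}\mathsf A(ds_1)\;
\tau\,\mathcal U_0(\tau)\;\mathsf B(ds_2).
\end{equation}
The densities of $\mathsf B$ on $L^1\cap L^2$, and of $\mathsf A$ from
$L^\infty$ to $L^2+L^\infty$, are $O(\langle s\rangle^{-3/2})$. Moreover,
$\|\tau\mathcal U_0(\tau)\|_{L^1\to L^\infty}\le C\tau^{-1/2}$. The region
$\tau<t/2$ thus contributes $O(1/t)$.

In the remaining region we use
$(2\pi i\tau)^{3/2}e^{i\tau\Delta/2}w\to\int w$, which holds boundedly and
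locally uniformly for $w\in L^1$. Dominated convergence gives, locally in
$L^2$,
\begin{equation}
t^{3/2}\mathcal U(t)\Phi=e^{-i\omega t}a(\Phi)\Psi
+e^{i\omega t}\,\overline{a(\Phi)}\,\sigma_1\overline\Psi+o(1)
\label{lin}
\end{equation}
for $\Phi=(\eta,\bar\eta)\in L^1\cap L^2$. Here, with $e_1=(1,0)$,
\[
\Psi=\int e^{i\omega s}\mathsf A(ds)\,e_1,\qquad
a(\Phi)=(2\pi i)^{-3/2}\int\Psi^T\sigma_3\Phi\;d^3r ,
\]
and the expression for $a$ uses $\mathcal H^T=\sigma_3\mathcal H\sigma_3$.

Since $(\mathcal H-\omega)e_1=Ve_1$, an integration in $s$ gives
$\mathcal H\Psi=\omega\Psi$. The function $\Psi-e_1$ is radial and is a limit
of $L^2$ functions in $L^2+L^\infty$. The radial equation then forces it to be
$O(1/r)$. Thus $\Psi=\frac12(f_*+p_*,f_*-p_*)$.

We now return to (\ref{duh}). On $s<t/2$ we apply (\ref{lin}) and dominated
convergence. For fixed $D\geq1$, the range $t/2<s<t-D$ contributes
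$O(D^{-1/2}t^{-3/2})$ by (\ref{disp}). The range $s>t-D$ contributes
$O(Dt^{-5/2})$ in $L^2$ by (\ref{source}). Letting $t\to\infty$ and then
$D\to\infty$, we find that $t^{3/2}\vec\eta(t)$ has the form (\ref{lin}), with
$a(\Phi)$ replaced by
\[
A=a(\vec\eta(0))-i\int_0^\infty e^{i\omega s}a(\mathcal F(s))\,ds .
\]
Expanding $|S+\eta|^2$ about $\bm R(t)$ gives (\ref{law}). The last integral is
$O(\epsilon^2)$. In $L^1$, $\eta(0)$ differs from $\epsilon\chi$ by a
combination of the eight modes, which $a$ annihilates, and by $o(\epsilon)$.
This proves (\ref{ampl}). \hfill$\square$

\section{Conclusions}
\label{sec:conclusions}

We have proved that droplets with $\mu$ near $-0.18$ self-evaporate. The bounds
of Appendix~\ref{appA} place the atom number at this point between $19$ and
$48$. These droplets have no bound excitation of any angular momentum, and they
relax under the full non-linear dynamics.

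Equation~(\ref{law}) gives the law behind the two late-time features reported
in Ref.~\cite{ferioli}. The oscillation frequency tends to the emission
threshold of the \textit{final} droplet. There is no constant damping rate: the
envelope is $t^{-3/2}$, which corresponds to a local rate $3/(2t)$. For generic
small perturbations the surviving oscillation is spherical, whatever their
initial shape.

We have not computed the length of $\mathcal I$, and we have not proved the
numerical endpoints $20.1$ and $94.2$. Theorem~\ref{th2} extends to any
$\omega$ at which the conclusions of Theorem~\ref{th1} hold, since its proof
uses nothing else. Large excitations, population imbalance and three-body
losses remain outside our analysis.

\appendix

\section{Bounding the droplet profile}
\label{appA}

In both appendices $\kappa^2=0.36$. The numerical claims concern explicit
elementary functions of one variable; where a bound is tight, we indicate the
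critical point. Put $Q_0=Q(0)$ and
\[
g=6Q^2-5Q^3-0.36,\quad F=Qg,\quad k=-\frac{u'}u=y-\frac1r,\quad
\nu=\frac{2y}r,\quad z=-\frac{Q'}r .
\]
The stationary equation gives
\begin{equation}
u''=-gu,\qquad y'=y^2+g-\nu,\qquad z=\frac1{r^3}\int_0^rF\,s^2ds,\qquad
u'=Q_0-\int_Q^{Q_0}\frac Fz\,dQ .
\label{ode}
\end{equation}
Thus $3z$ is the mean of $F$ over the ball of radius $r$. We have
$g\le0.92<0.96^2$ and $F\le0.774$. The function $F$ increases on $[0.5,0.876]$
and decreases above $0.877$. In particular,
\begin{equation}
z\le0.258,\qquad Q\ge Q_0-0.129r^2 .
\label{zb}
\end{equation}

\textit{First bounds.} Put $d=0.6-k$. Since $Q<1.2$ \cite{lewin}, the formula
$ud=\int_r^\infty e^{-0.6(s-r)}(6Q^2-5Q^3)u\,ds$ shows that $d>0$, and that
$d/Q^2\to5/2$ at infinity. Together with Sturm comparison, this gives
\begin{equation}
y\le\bar y\equiv\frac1r+\min\{0.6,\,-0.96\cot(0.96r)\},\qquad
u\ge Q_0\frac{\sin(0.96r)}{0.96},
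\label{sturm}
\end{equation}
where the trigonometric bounds are used only for $r<3$.

At a zero of $d-\alpha-\beta Q^2$, the derivative of this function equals
\begin{equation}
\mathcal B=\alpha(1.2-\alpha)+Q^2\big[2.4\beta-4\alpha\beta-6+2\beta/r+5Q
-3\beta^2Q^2\big].
\end{equation}
Considering the last zero gives two rules on a region $\{Q\le q\}$:
\begin{itemize}
\item If $\alpha>0$ and $\mathcal B>0$, then $d<\alpha+\beta Q^2$.
\item If $\alpha=0$, $\beta<5/2$ and $\mathcal B<0$, then $d>\beta Q^2$.
\end{itemize}

\textit{Proof that $Q_0<1$.} Suppose that $Q_0\ge1$, so that
$r^2\ge(1-Q)/0.129$. For $(\alpha,\beta)=(0,1.52)$, the condition
$\mathcal B<0$ is
\[
3.04/r<2.352-5Q+6.9312Q^2 .
\]
For $Q\le0.42$, the left side is at most $1.434$ and the right side exceeds
$1.45$. On $[0.42,0.63]$, convexity bounds the left side by
$1.434+1.72(Q-0.42)$, and the resulting quadratic has negative discriminant.
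Hence $d>0.6$ at $Q=0.63$, which means $u'>0$ there.

On the other hand, $z\le F/3$ while $Q\ge0.88$, and
$\int_{0.63}^{0.88}F\,dQ>0.1668$. At $Q=0.63$, Eq.~(\ref{ode}) then gives
$u'\le2.64-2Q_0-0.1668/0.258<0$. This is a contradiction.

It follows that
$[u'^2-u^2(0.36-3Q^2+2Q^3)]'=-6u^2Q^2(1-Q)/r<0$. Integrating from infinity, and
using $k\to0.6$, we find
\begin{equation}
k>\sqrt{0.36-3Q^2+2Q^3}>0\qquad\text{for }Q\le0.4 .
\label{kb}
\end{equation}

\textit{A comparison profile.} On $[0,1]$ we have
$F\ge\underline F\equiv\min\{0.64,\,1.5Q-0.5\}$, with equality at $Q=1$ and a
margin $0.004$ near $Q=0.46$. For $Q_0\le a\le1$, let $\bar Q_a$ solve
$\Delta\bar Q_a=-\underline F(\bar Q_a)$ with $\bar Q_a(0)=a$. Explicitly,
$\bar Q_a=a-8r^2/75$ until it reaches $0.76$. After that point,
$r\bar Q_a-r/3$ is the matching sinusoid of wave number $\sqrt{3/2}$.

The difference $w=r(\bar Q_a-Q)$ satisfies $w''+cw\ge0$, $w(0)=0$ and
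$w'(0)\ge0$. Here $0\le c(r)\le3/2$, and $c=0$ where both profiles exceed
$0.76$. By Sturm comparison, $Q\le\bar Q_a$ for $r\le2.56<\pi/\sqrt{3/2}$.

\textit{Proof that $Q_0>0.86$.} Suppose that $Q_0\le0.86$. On $[0,2.56]$ the
function $r\bar Q_{0.86}$ has its maximum $0.9746\ldots$ near $r=1.84$, and
$\bar Q_{0.86}(2.56)<0.4$. With (\ref{kb}), this gives $u\le0.975$ everywhere,
that is, $1/r\ge Q/0.975$. For $(\alpha,\beta)=(0.028,1.74)$ we obtain
\[
\mathcal B\ge0.0328-Q^2(2.019-8.569Q+9.083Q^2)>0\qquad(Q\le0.575).
\]
Indeed, the subtracted term is below $0.0281$ at its local maximum near
$Q=0.235$, and below $0.0314$ at the endpoint.

Since $d\to\infty$ as $r\to0$, the level $Q=0.575$ is attained, and $d<0.604$
there. However, $z\ge F/3$ down to this level, so (\ref{ode}) gives
$u'\ge1.725-2Q_0\ge0.005$. This implies $d>0.605$, a contradiction.

From (\ref{sturm}) and $k<0.6$ we now have
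\begin{equation}
u\ge\underline u\equiv
\begin{cases}0.895\sin(0.96r),&r\le2.2,\\
0.767\,e^{-0.6(r-2.2)},&r>2.2.\end{cases}
\label{low}
\end{equation}

\textit{Upper bounds.} Take $a=1$. By (\ref{zb}), $c=0$ on $[0,0.88]$. The
comparison $Q\le\bar Q_1$ therefore extends up to
\[
r=0.88+\frac{\pi-\arctan(0.88\sqrt{3/2})}{\sqrt{3/2}}>2.77 .
\]
For $r\ge1.5$, with $s=\sqrt{3/2}\,(r-1.5)$,
\[
r\bar Q_1=\frac r3+0.64\cos s-\frac{4}{75\sqrt{3/2}}\sin s .
\]
On $[0,2.75]$ the maxima of $r\bar Q_1$ and $r^2\bar Q_1$ lie near $r=1.80$ and
$r=2.47$, and are below $1.19$ and $2.53$. At $r=2.75$ we have $u<0.9$ and
$Q<0.327$. Beyond this point (\ref{kb}) gives $k>0.33$. Consequently
\begin{equation}
u\le1.2,\qquad r^2Q\le2.56,\qquad Q\le0.85\quad\text{for }r\ge1.2 .
\label{up}
\end{equation}

Now take $(\alpha,\beta)=(0.005,2)$. By (\ref{up}), the bracket in $\mathcal B$
is at least $-1.24+2.5\sqrt Q+5Q-12Q^2$. This is positive on $[0.25,0.41]$. On
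$[0,0.25]$ it is at least $7Q-1.24$, so that $\mathcal B\ge0.005975-0.00577$.
Hence $k\ge0.595-2Q^2$ for $Q\le0.41$, and
\begin{align}
y&\ge\underline y\equiv0.595+1/r-13.11/r^4 &&(r\ge2.5),\label{yb}\\
\nu&\ge\underline\nu\equiv\tfrac54\sqrt Q\,\big(\tfrac58\sqrt Q+0.595-2Q^2\big)
&&(Q\le0.41),\label{nub}\\
u&\le0.283\,e^{-0.595(r-5)} &&(r\ge2.75).\label{tail}
\end{align}
For (\ref{tail}) we used $y\ge0.595$, which gives
$2\int_{2.75}^\infty Q^2dr\le0.327^2/0.595<0.18$.

\textit{Bounds on $\nu$.} While $Q\ge0.73$ we have $F\ge0.64$, and so
$\nu\ge0.426/Q$. On $[2.5,2.6]$, Eq.~(\ref{yb}) gives $\nu>1/2$. Between these
two regions $0.256\le Q\le0.73$, and so $b>1/2$. At a critical point of $\nu$,
Eq.~(\ref{ode}) and $g'=-yb$ give $r\nu''=2y(\nu-b)$. Thus $\nu$ cannot have a
minimum below $1/2$ there, and
\begin{equation}
\nu\ge0.42\quad(r\le1.2),\qquad \nu\ge1/2\quad(1.2\le r\le2.6).
\label{nu2}
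\end{equation}

\textit{Monotonicity of $y/r^2$.} The derivative of $y/r^2$ has the sign of
\[
\Xi=y^2+g-2\nu=k(k-2/r)+g-3/r^2 ,
\]
and $\Xi(0)=-g(Q_0)/3<0$. We show that $\Xi$ has no first zero.
\begin{itemize}
\item If $0\le k\le2/r$, then $g\le2.07Q^2<3/r^2$ by (\ref{up}), so $\Xi<0$.
\item If $k>2/r$, then $r>10/3$ and $\Xi<6Q^2-7/r^2<0$.
\item If $k<0$, then at a zero $\Xi'=y(4k/r-b)$. This is negative for
$Q\le0.8$. For $Q>0.8$ we use (\ref{zb}) and $r^2\le75(1-Q)/8$, which give
\[
r^2\Xi'/y\le\tfrac{75}8(1-Q)\,[1.29+15(Q-0.8)]-4<-1 .
\]
\end{itemize}
This completes the proof of Lemma~\ref{lem1}. Integrating (\ref{low}),
(\ref{tail}) and $u\le\min(r,1.2)$ also gives $19<N<48$.

\section{The monopole inequality}
\label{appB}

\textit{Hardy weights.} Let $Q(r_0)=0.41$. Define $\xi=r(Q-0.41)$ for $r<r_0$
and $\xi=0.41-Q$ for $r>r_0$. The stationary equation gives
$T_\pm\xi=M_\pm\xi$ on each side, where
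\begin{gather*}
M_\pm=Q\,\frac{P_\pm-0.36}{Q-0.41}\quad(r<r_0),\qquad
M_\pm=Q\,\frac{\nu+0.36-P_\pm}{0.41-Q}\quad(r>r_0),\\
P_+=7.38Q-20.2Q^2+15Q^3,\qquad P_-=2.46Q-2.05Q^2 .
\end{gather*}
Since $\xi>0$, the substitution $w=\xi\tilde w$ shows that
\begin{equation}
T_\pm[w]\ge\int M_\pm w^2dr\qquad\text{if }w(0)=w(r_0)=0 .
\label{hardy}
\end{equation}

Both weights are positive. On $[0.41,1]$ we have $P_-\ge0.41$ and $P_+>0.38$,
the minimum of $P_+$ being near $Q=0.64$. On $[0,0.41]$ we have
$\underline\nu+0.36-P_+>0.015$, with minimum near $Q=0.2$, and
$M_-=M_++b$.

Put $G=0.36M_-/(0.36+M_-)$ and $M=M_++G$. We need three bounds:
\begin{align}
G&\ge0.878Q\quad(Q\le\tfrac14),\qquad G\ge0.2\quad(\tfrac14\le Q\le0.85),
\label{G}\\
M&\ge Q^2\max\{0.74,\;7.4(Q-0.625)\}\quad(0.67\le Q\le1),\label{M1}\\
M&\ge1.7Q\quad(r\ge5).\label{M2}
\end{align}

For $Q\le1/4$ we have $\underline\nu\ge P_-$, since $(\underline\nu-P_-)/Q$
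decreases and is positive at $1/4$. This gives $G\ge36Q/41$. The second bound
in (\ref{G}) is equivalent to $M_-\ge0.45$. It follows from $M_-\ge b$ for
$Q<0.41$, and from the explicit formula for $Q>0.41$.

In (\ref{M1}), $M/Q^2$ is an explicit rational function of $Q$. Its values,
truncated to three decimals, are
\[
\begin{array}{c|cccccccc}
Q&0.67&0.71&0.74&0.77&0.80&0.83&0.86&1\\ \hline
M/Q^2&0.743&0.807&0.928&1.097&1.301&1.535&1.791&3.153
\end{array}
\]
and the two bounds are tightest near $Q=0.67$ and $Q=0.80$.

For $r\ge5$, Eqs.~(\ref{yb}) and (\ref{tail}) give $Q<0.06$ and
$\nu/Q=2y/u\ge5.4$. Then $M_+\ge0.83Q$, because $0.0197-1.15Q+19Q^2>0$. With
(\ref{G}), this proves (\ref{M2}).

\textit{Reduction to one integral.} Let $0\ne f\perp u$. We add a multiple of
$u$ to $p$ so that $p(r_0)=0$; this does not change $\mathcal E_0$. Using
(\ref{hardy}) and minimizing pointwise over $p$, we get
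\[
\mathcal E_0[f,p]\ge T_+[f]+\int Gf^2dr .
\]
If $f(r_0)=0$, this is positive by (\ref{hardy}). Otherwise we normalize so
that $f(r_0)=\psi(r_0)$. We have $T_+\psi=-\gamma u$, where
\[
\gamma=(0.36+2/r^2)\,y .
\]
Apply (\ref{hardy}) to $f-\psi$, and add the vanishing term $\int uf$. With
$x=f/u$ and $\delta=\gamma-1/2$, the result is
\begin{equation}
\mathcal E_0\ge\int u^2n\,dr,\qquad
n=y\gamma-2\delta x+M_+(x-y)^2+Gx^2 .
\end{equation}
Completing squares gives, for every $x$,
\begin{equation}
n\ge y\gamma-\frac{\delta^2}G,\qquad
n\ge y\Big(\frac12-|\delta|\Big)-\frac{\delta^2}M .
\label{n}
\end{equation}
For the second bound, split $2\delta x$ in the proportions $G/M$ and $M_+/M$.

We shall show that
\begin{equation}
\int u^2n\,dr\ge\int\theta\,u^2y\,dr-0.152-0.143 ,
\label{budget}
\end{equation}
where $\theta=0$ on $(0,1)$, $\theta=0.16$ on $[1,1.4)$, and
$\theta=0.35\min\{1,(4.6/r)^2\}$ for $r\ge1.4$.

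\textit{Core, $r\le1.2$.} Here $\bar y\le0.3072r+0.022r^3$. With (\ref{nu2}),
this gives
\[
r|\delta|\le E(r)\equiv0.615-r/2+r^2/6 .
\]
We use the second bound in (\ref{n}). By (\ref{zb}) and (\ref{M1}),
\[
\frac{u^2\delta^2}M\le\frac{E^2}{\max\{0.74,\;1.739-0.9546r^2\}} .
\]
Each of the two ratios is convex, so the trapezoidal rule bounds its integral
from above. At $r=0,0.2,\dots,1$, the ratio with the variable denominator is at
most
\[
0.2176,\quad0.1601,\quad0.1230,\quad0.1008,\quad0.0918,\quad0.1012 .
\]
Its integral over $[0,1]$ is therefore below $0.1271$. The other ratio
contributes less than $0.0196$ on $[1,1.2]$.

The factor $1/2-|\delta|$ can be negative only for $r<0.7$. By (\ref{zb}), this
costs at most $\int_0^{0.7}0.258r^2\cdot0.615(1-r/0.7)\,dr<0.0046$. On
$[1,1.2]$ the same factor exceeds $0.16$. The total loss in the core is below
$0.152$.

\textit{Surface, $1.2\le r\le3.3$.} By (\ref{low}), (\ref{up}) and (\ref{G}),
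$G\ge0.2$ up to $r=2.6$ and $G\ge0.1$ up to $r=3.3$. The first bound in
(\ref{n}) gives $n/y\ge\gamma-\delta^2/(Gy)$. This expression is concave in
$y$, so we need only evaluate it at the lower and upper bounds for $y$:
\[
\begin{array}{c|c|c|c}
r&G\ge&\text{range of }y&\text{least value (truncated)}\\ \hline
{[1.2,1.4]}&0.2&[r/4,\bar y]&0.166\ \ (r=1.2,\ y=\bar y)\\
{[1.4,2.6]}&0.2&[r/4,\bar y]&0.3507\ \ (r=1.4,\ y=\bar y)\\
{[2.6,3.3]}&0.1&[\underline y,\bar y]&0.362\ \ (r=3.3,\ y=\underline y)
\end{array}
\]
In the middle row the other local minima are $0.361$, at the corner
$r=2.218\ldots$ of $\bar y$, and $0.374$, near $r=2.2$ on the line $y=r/4$.
Thus $n\ge\theta y$ throughout this region.

\textit{Tail, $r\ge3.3$.} Equations~(\ref{sturm}) and (\ref{yb}) give
\[
\theta\le(0.36+2/r^2)\,\underline y\le\gamma<1/2 .
\]
The second bound in (\ref{n}) therefore yields $n\ge\theta y-\delta^2/M$. The
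same lower bound on $\gamma$ gives
\[
r\delta^2\le0.065(r-3)\quad(3.3\le r\le5),\qquad
r\delta^2\le0.09(r-3.5)\quad(r\ge5).
\]
At $r=3.3,4,5,7,10$, our bound on $r\delta^2$ is at most
$0.018,0.053,0.128,0.299,0.559$, and its ratio to $r$ tends to $0.2858^2<0.09$.
By (\ref{tail}), (\ref{G}) and (\ref{M2}), the loss
$\int u^2\delta^2/M\,dr$ is at most
\[
\frac{0.283}{0.878}\int_{3.3}^50.065(r-3)\,e^{-0.595(r-5)}dr
+\frac{0.283}{1.7}\int_5^\infty0.09(r-3.5)\,e^{-0.595(r-5)}dr<0.0623+0.0802 .
\]
This proves (\ref{budget}).

\textit{The positive term.} Since $u^2y=-r^2QQ'$, an integration by parts gives
\[
\int\theta u^2y\,dr=0.08\,u(1)^2+0.095\,u(1.4)^2
+0.16\int_1^{1.4}\frac{u^2}r\,dr+0.35\int_{1.4}^{4.6}\frac{u^2}r\,dr .
\]
We insert (\ref{low}). The function $\underline u^2/r$ is concave on $[1,2.2]$,
where we use the trapezoidal rule. It is convex on $[2.2,4.6]$, where we use
the midpoint rule. With step $0.2$ in the first integral and $0.4$ in the
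second, the expression exceeds
\[
0.08(0.537)+0.095(0.760)+0.16(0.218)+0.35(0.335+0.162)>0.32 .
\]
By (\ref{budget}), $\mathcal E_0>0.32-0.152-0.143>0$. This proves
Lemma~\ref{lem2}.

\end{document}
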